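\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cyc}{CycCov}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\V}{{\rm V}}
\newcommand{\E}{{\rm E}}
\newcommand{\cO}{\mathcal{O}}

\title[Vertex-transitive graphs of large diameter]{Hamilton paths in vertex-transitive graphs of large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hamilton paths in vertex-transitive graphs are often found by lifting a cycle along a cyclic covering projection, which requires detailed knowledge of the quotient. We develop a method that only requires the cover to be long. We use it to show that there is a constant $c>0$ such that every connected vertex-transitive graph of order $n$ and diameter at least $n^{1-c}$ has a Hamilton path. In particular, Lov\'asz's conjecture holds for all large vertex-transitive graphs of tree-width at most $n^{c/2}$, and for all sufficiently long vertex-transitive cyclic covers of any fixed voltage graph.
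\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A graph admitting a cyclic group of automorphisms with few orbits on vertices can be described by a small quotient and a list of voltages. Poto\v{c}nik and Toledo \cite{PT} extended this description to groups with orbits of unequal size, and used it to classify the cubic vertex-transitive graphs in which such a group has at most three orbits. A long-standing reason for studying these graphs is Lov\'asz's conjecture that every finite connected vertex-transitive graph has a Hamilton path. Many of its known cases were proved by lifting a cycle from a cyclic quotient (see \cite{Alspach,KM}). This approach depends on finding a suitable cycle in the quotient, and becomes difficult as the number of orbits grows.

Results that assume nothing about the order of the graph or the structure of its automorphism group are scarce. Christofides, Hladk\'y and M\'ath\'e \cite{CHM} found Hamilton cycles in large vertex-transitive graphs of order $n$ and valency at least $\varepsilon n$. Bedert, Dragani\'c, M\"uyesser and Pavez-Sign\'e \cite{BDMP} did so for Cayley graphs of valency at least $n^{1-c}$. In general, Ma and Zhao \cite{MZ} have shown that there is a cycle of length $\Omega(n)$.

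We have two aims. The first is to develop a way of constructing Hamilton paths in a long cyclic cover without knowing any long cycle in the quotient. The second is to apply it to the graphs at the opposite extreme from the dense ones, and prove the following theorem.

\begin{theorem}
\label{the:main}
There is a constant $c>0$ such that every connected vertex-transitive graph of order $n$ and diameter at least $n^{1-c}$ has a Hamilton path.
\end{theorem}

\begin{corollary}
\label{cor:main}
Let $\Gamma$ be a connected vertex-transitive graph of sufficiently large order $n$. Then $\Gamma$ has a Hamilton path in each of the following cases:
\begin{enumerate}
\item $\Gamma$ has tree-width at most $n^{c/2}$;
\item $\Gamma$ is a cyclic generalised cover $\Cyc(\Delta,\lambda,\iota,\zeta)$ in the sense of \cite{PT}, all voltages satisfy $|\zeta(x)|\le u$ for some $u\ge 1$, and the greatest common divisor of the fibre sizes $\iota(v)$ is at least $3un^{1-c}$;
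\item $\Gamma$ is cubic and has an automorphism with at most $n^{c/3}$ orbits on vertices whose centraliser is vertex-transitive.
\end{enumerate}
\end{corollary}

\begin{remark}
To our knowledge, Theorem~\ref{the:main} has not appeared even for cubic Cayley graphs of diameter at least $\varepsilon n$. The closest earlier result is \cite[Theorem 3.2]{MZ}. It applies to a wider class of slowly growing graphs and gives a cycle missing at most $n^{19/20}$ vertices. Like that result, ours starts from a structure theorem of DeVos and Mohar \cite{DM}. For related results on particular infinite graphs, see \cite{LMM,MR}.

We obtain Hamilton paths only, and do not decide whether these graphs have Hamilton cycles. Graphs of smaller diameter, such as square tori, are not covered even if they admit a cyclic group with few orbits. We have not tried to optimise $c$.
\end{remark}

Section~\ref{sec:prelim} contains the preliminaries. In Section~\ref{sec:covers}, we unroll the graph into an infinite cyclic cover and partition the cover into a few parallel infinite paths, called strands. The task is then to reconnect the strands so that they close up into a single path in the finite graph.

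We will have little control over the permutation of the strands caused by any one modification. It can be cancelled only by running the modification backwards, which is not possible in the graph. In Section~\ref{sec:layered}, we show that in a long cover one may nevertheless argue as though it were possible. Sections~\ref{sec:lens} and~\ref{sec:one} supply the modifications, and the proofs are completed in Section~\ref{sec:proof}.

\section{Concerning graphs and permutations}
\label{sec:prelim}

Graphs are simple and locally finite, unless they are called multigraphs. For a set $A$ of vertices, $\partial A$ is the set of vertices outside $A$ with a neighbour in $A$. A {\em $2$-factor} is a spanning subgraph in which every vertex has valency $2$. A finite connected graph having a $2$-factor with at most two cycles clearly has a Hamilton path. We will often use K\H{o}nig's theorem that every edge of a finite regular bipartite multigraph lies in a perfect matching.

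A finite vertex-transitive graph is {\em $(s,t)$-ring-like} if its vertex-set is partitioned into sets $B_i$ of size $s$, where $i\in\ZZ_m$, such that every automorphism permutes these sets by a map $i\mapsto\pm i+a$, and adjacent vertices lie in sets at cyclic distance at most $t$.

\begin{theorem}
\label{the:DM}
\cite[Theorem 1.9]{DM}
Let $\Gamma$ be a connected vertex-transitive graph of order $n$. Let $A$ be a set of at most $n/2$ vertices such that $A\cup\partial A$ induces a connected subgraph, and let $k=|\partial A|$. If $\diam(\Gamma)\ge31(k+1)^2$ and $|A|>2k^3+k^2$, then $\Gamma$ is $(s,t)$-ring-like for some $s,t$ with $2st\le k$.
\end{theorem}

Permutations are composed from right to left, and fixed points count as cycles. We need three elementary lemmas.

\begin{lemma}
\label{lem:three}
Suppose that the supports of some $3$-cycles form a connected hypergraph on a set $T$. Then every even permutation of $T$ is a product of at most $3|T|^4$ of these $3$-cycles and their inverses.
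\end{lemma}

\begin{proof}
It is well known that they generate $\Alt(T)$. Hence any $3$-subset can be mapped to any other by a word of length at most $|T|^3$, and every $3$-cycle has length at most $2|T|^3+1$. An even permutation is a product of at most $|T|$ $3$-cycles.
\end{proof}

\begin{lemma}
\label{lem:count}
Let $T$ be the disjoint union of $T_1$ and $T_2\ne\emptyset$, and let $H$ be the group of even permutations of $T$ preserving $T_1$. Let $\pi\in\Sym(T)$, and suppose that $T_1=\emptyset$ or $\pi(T_1)\ne T_1$. Then $\pi x$ has at most two cycles for at least $|H|/|T|^2$ elements $x\in H$.
\end{lemma}

\begin{proof}
We may work with the conjugate $x\pi$. Choose $x=x_1x_2$ uniformly from $\Sym(T_1)\times\Sym(T_2)$. If $T_1\neq\emptyset$, let $\pi_1\in\Sym(T_1)$ agree with $\pi$ on $T_1\cap\pi^{-1}(T_1)$. With probability $1/|T_1|$ the permutation $x_1\pi_1$ is a single cycle. In that event no cycle of $x\pi$ lies inside $T_1$, because $\pi(T_1)\ne T_1$. For fixed $x_1$, the first return map of $x\pi$ to $T_2$ is uniformly distributed. Hence $x\pi$ is a single cycle with probability at least $1/|T|^2$.

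All $x$ with this property have the same sign. If they are odd, multiply each of them by a fixed transposition preserving $T_1$.
\end{proof}

\begin{lemma}
\label{lem:digraph}
Let $D$ be a connected digraph on $\ell$ vertices, without loops or repeated arcs, in which all in- and out-valencies equal $d\ge2$. Regard its directed cycles as permutations. Then every $3$-cycle in $\Sym(\V(D))$ is a product of $O(\ell^4)$ of them and their inverses.
\end{lemma}

\begin{proof}
Since $D$ is strongly connected, the group $H$ generated by its cycles is transitive. Given a cycle $C$ and a vertex $x$ on it, leave $x$ along an arc not in $C$, return to $C$ by a shortest path, and follow $C$ to $x$. We call the resulting cycle $C'$ a {\em detour} of $C$. The common vertices of $C$ and $C'$ form a non-empty interval of each cycle, and a proper interval of at least one.

Suppose that $H$ has a non-trivial system of blocks. A cycle not contained in a block is a union of blocks, and these are the orbits of a non-trivial rotation of the cycle. Let $C$ be such a cycle and let $C'$ be a detour. If $C'$ lay in a block, then that block would contain two consecutive vertices of $C$, which is impossible. Hence the common interval is a union of blocks. But a proper interval is not preserved by a non-trivial rotation. Thus $H$ is primitive.

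Now let $C$ be a shortest cycle, of length $g$. If $g\le3$, then $H$ contains the alternating group by Jordan's theorem. The result follows on conjugating $C$ by words of length at most $\ell^3$.

Suppose that $g\ge4$. As $C$ has no chords, counting the arcs leaving it gives $g(d-1)\le(\ell-g)d$, so $\ell-g\ge2$. If $\ell-g=2$, then $g=4$, $d=2$, and a vertex outside $C$ has two in-neighbours and two out-neighbours on $C$. This gives a cycle of length at most $3$, a contradiction. Hence $C$ fixes at least three points, and $H$ is $4$-transitive by another theorem of Jordan (see \cite[Section 3]{Jones}).

Let $C'$ be a detour, meeting $C$ in the path $p_1,\ldots,p_r$. The permutations $CC'$ and $C'C$ differ at $p_r$. Elsewhere they can differ only at $p_{r-1}$ and at the two predecessors of $p_1$. The commutator of $C$ and $C'$ is thus a $3$-cycle or a double transposition. Every permutation of the same type is conjugate to it by a word of length at most $\ell^4$, and every $3$-cycle is a product of two double transpositions.
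\end{proof}

\section{Infinite cyclic covers}
\label{sec:covers}

Until Section~\ref{sec:proof}, let $\Gamma$ be a connected vertex-transitive $(s,t)$-ring-like graph of order $n$, where $2st\le k$ and $n>k^2$. A quantity is {\em small} if it is at most $k^C$ for an absolute constant $C$.

\subsection{Heights}

\begin{lemma}
\label{lem:cover}
There are a connected graph $X$, a vertex-transitive group $G\le\Aut(X)$, a {\em height function} $h\colon\V(X)\to\RR$ and a $G$-invariant set of edges, called {\em tight}, with the following properties.
\begin{enumerate}
\item Every $g\in G$ satisfies $h\circ g=\pm h+a_g$ for a constant $a_g$. Let $G^+$ be the subgroup on which the sign is positive. Some $z\in G^+$ with $a_z>0$ generates a normal subgroup of $G$, and $X/\langle z\rangle\cong\Gamma$.
\item The heights of the ends of a tight edge differ by $1$. Every vertex is the lower end of a tight edge and the upper end of a tight edge. At most $k$ vertices have height in $[0,1)$.
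\item If two vertices are joined by a path of tight edges and their heights differ by an even integer, then they lie in the same $G^+$-orbit.
\item For every $G$-orbit $\cO$ of non-tight edges there are a function $h_\cO$ and a rational number $\eta\in[0,1)$, with numerator at most $k$, such that $h_\cO$ changes by $\pm\eta$ along every edge of $\cO$. The difference $h_\cO-h$ has absolute value at most $k$, is $G^+$-invariant and is constant along tight edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the pairs $(v,i)$ with $i\in\ZZ$ and $v\in B_i$, and join $(v,i)$ to $(v',i')$ if $v$ is adjacent to $v'$ and $|i-i'|\le t$. Since $m>2t$, this graph covers $\Gamma$. Each automorphism $g$ of $\Gamma$ has lifts $(v,i)\mapsto(g(v),\pm i+a)$. Let $X$ be a component, let $G$ be the group induced on $X$ by the lifts preserving it, and put $h_0(v,i)=i$.

If $X$ were finite, then $G^+$ would preserve $h_0$, so $h_0$ would take at most two values, although $X$ projects onto $\Gamma$. Hence $X$ is infinite, and the lifts of the identity form an infinite cyclic normal subgroup $\langle z\rangle$ of $G$.

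The group $G^+$ is either transitive or has two orbits $V^+$ and $V^-$, which are swapped by the other elements of $G$. Call an edge {\em straight} if its ends lie in the same $G^+$-orbit. For any other edge $v^+v^-$ put $\delta=h_0(v^-)-h_0(v^+)$. This number is constant on $G$-orbits of edges. The {\em span} of an edge is the absolute difference of the heights of its ends.

Suppose first that the largest span $\tau$ of a straight edge is positive. Let the tight edges be the straight edges of span $\tau$, and put $h=h_0/\tau$. For a straight orbit take $h_\cO=h$. For any other orbit, add $\delta/\tau$ to $h$ on $V^+$, which gives $\eta=0$.

Suppose now that no straight edge has positive span. As $h_0$ is unbounded, $G^+$ has two orbits and $\delta$ is not constant. Add $(\delta_{\max}+\delta_{\min})/2$ to $h_0$ on $V^+$ and divide the result by $\tau=(\delta_{\max}-\delta_{\min})/2$ to obtain $h$. Let the tight edges be those with $\delta\in\{\delta_{\min},\delta_{\max}\}$, and take $h_\cO=h$ for every $\cO$.

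In both cases $\tau\le t$, and before the division by $\tau$ all spans lie in $\frac12\ZZ$. This gives the bounds in (2) and (4). Tight edges preserve the $G^+$-orbit in the first case and change it in the second, which gives (3). The remaining assertions are immediate.
\end{proof}

A {\em tube} is a component of the graph formed by the tight edges. A {\em layer} of a tube is the set of its vertices of a given height, and a {\em gap} is the bipartite graph of tight edges between two consecutive layers. Since $G$ is vertex-transitive, all layers have the same size. By (3), the height-preserving elements stabilising a tube are transitive on each of its layers. Hence every gap is regular. By (2) and (3), we may also fix an element $\rho\in G^+$ that raises all heights by $2$.

\subsection{Strands}

Choose a perfect matching in every gap, invariantly under $\rho$. This defines a permutation $\sigma$ of $\V(X)$ that commutes with $\rho$ and maps each vertex to a neighbour one unit higher. The orbits of $\sigma$, regarded as two-way infinite paths, are the {\em strands}. They form a $2$-factor $F$ of $X$. Let $S$ be the set of strands and let $w=|S|\le k$.

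We identify $\V(\Gamma)$ with the set of vertices of height in $[0,L)$, where $L=a_z$. Each strand has one vertex per unit of height, so $L=n/w$. The edges $v\sigma(v)$ with $0\le h(v)<L$ project to a $2$-factor of $\Gamma$. In it, the last vertex of each strand $x$ is joined to the first vertex of a strand $\gamma(x)$. The cycles of this $2$-factor correspond to those of $\gamma\in\Sym(S)$. We may therefore assume that $w\ge3$.

\begin{lemma}
\label{lem:route}
From any vertex, every strand in the same tube can be reached by an ascending path of at most $2w^2$ tight edges.
\end{lemma}

\begin{proof}
Consider the pairs $(v,v')$ of vertices in a common layer. Draw an arc from $(v,v')$ to $(u,\sigma(v'))$ whenever $vu$ is an ascending tight edge. Modulo $\rho$, this digraph has at most $2w^2$ vertices. Every tight edge belongs to some choice $\sigma'$ of $\rho$-invariant matchings, and $(\sigma',\sigma)$ permutes the vertices of the quotient. Hence every arc of the quotient lies on a directed cycle. Since the tube is connected, $(v,v')$ is joined to a diagonal pair by an undirected walk. It is therefore joined to one by a directed path of length at most $2w^2$.
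\end{proof}

Theorem~\ref{the:main} will follow from the next two claims, which hold for a suitable absolute constant $C$.

\begin{claim}
\label{cl:many}
If $X$ has at least two tubes and $n\ge k^C$, then $\Gamma$ has a Hamilton path.
\end{claim}

\begin{claim}
\label{cl:one}
If $X$ has only one tube and $n\ge k^C$, then $\Gamma$ has a Hamilton path.
\end{claim}

In both proofs we modify $F$ within a small range of heights starting at $0$. The assumption $n\ge k^C$ serves only to ensure that this range lies below $L-1$, so that the modification can be made in $\Gamma$.

\section{Layered voltage graphs}
\label{sec:layered}

\begin{definition}
A {\em layered voltage graph} consists of:
\begin{itemize}
\item non-empty finite sets $Q_i$, $i\in\ZZ$, called {\em levels};
\item a regular bipartite multigraph of positive valency between $Q_i$ and $Q_{i+1}$, for each $i$;
\item a finite set $P_q$ of {\em positions} for each vertex $q$;
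\item a bijection $P_q\to P_{q'}$, called the {\em voltage}, for each edge from $q\in Q_i$ to $q'\in Q_{i+1}$.
\end{itemize}
\end{definition}

An edge traversed downwards carries the inverse voltage, and the voltage of a walk is the composite of the voltages along it. Fix a set $T$ of $|P_q|$ {\em tokens}. A {\em state} over $q$ is a bijection $T\to P_q$, and a walk carries states to states by its voltage. Suppose that some states are declared to be {\em good}.

In our applications only ascending walks correspond to subgraphs of $\Gamma$. The next lemma allows us to use arbitrary walks. Its proof adapts a growth argument from \cite{BS}; the comparison of directed and undirected distances in Cayley graphs goes back to Babai \cite{Babai}.

\begin{lemma}
\label{lem:ascend}
Let $M\ge2$ be an integer with $|T|\le M$ and $|Q_i|\le M$. Suppose that for every vertex $q$ there is a probability distribution on the walks of length at most $M$ starting at $q$, under which each state over $q$ is carried to a good state with probability at least $1/M$. Then every state over a vertex of $Q_0$ is carried to a good state by some ascending walk of length at most $8M^6$.
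\end{lemma}

\begin{proof}
Call a state {\em reachable} if it arises from the given state by an ascending walk, and let $A_j$ be the set of reachable states over $Q_j$. A perfect matching between $Q_j$ and $Q_{j+1}$ induces a bijection between the states over these levels, and this bijection maps $A_j$ into $A_{j+1}$. Hence $|A_j|\le|A_{j+1}|$. Moreover, since every edge lies in a perfect matching, a step down along a given edge carries at most $|A_{j+1}|-|A_j|$ reachable states to unreachable ones.

Put $\varepsilon=1/(2M^3)$. We have
\[
|A_j|\le M\cdot M!<e^{M^2}\le(1+\varepsilon)^{4M^5}.
\]
Divide $[0,8M^6]$ into $4M^5$ intervals of length $2M$. One of them, say $[i-M,i+M]$, must satisfy $|A_{i+M}|\le(1+\varepsilon)|A_{i-M}|$. Within this interval, $|A_{j+1}|-|A_j|\le\varepsilon|A_i|$.

Choose $q\in Q_i$ such that the set $B$ of reachable states over $q$ has size at least $|A_i|/M$. Any walk of length at most $M$ from $q$ carries at most $M\varepsilon|A_i|\le|B|/(2M)$ elements of $B$ to unreachable states. By averaging, some such walk carries at least $|B|/M$ elements of $B$ to good states. One of these good states is reachable.
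\end{proof}

\section{Lenses and the proof of Claim~\ref{cl:many}}
\label{sec:lens}

Suppose that $X$ has at least two tubes. Let $\Sigma$ be the graph on $S$ in which two strands are adjacent if their tubes are distinct and joined by an edge of $X$. This graph is connected. It is also vertex-transitive, because $G$ is transitive on the tubes and strands in the same tube have the same neighbours.

\subsection{Lenses}

Let $I$ be a bounded interval. Consider a $2$-factor of $X$ that has no finite cycles and differs from $F$ only in edges with both ends at heights in $I$. Its components join the $w$ lower tails and the $w$ upper tails of the strands in pairs.

\begin{definition}
Such a $2$-factor is a {\em lens} in $I$ if it joins exactly one pair of lower tails, and hence exactly one pair of upper tails. The corresponding pairs of strands $e$ and $f$ are its {\em cap} and its {\em cup}. The remaining components define a bijection $S\setminus e\to S\setminus f$.
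\end{definition}

\begin{lemma}
\label{lem:lens}
There is a small number $b$ with the following property. For every interval $I$ of length $b$ there is a permutation $\Lambda$ of $\E(\Sigma)$ such that each $e\in\E(\Sigma)$ is the cap of a lens in $I$ with cup $\Lambda(e)$.
\end{lemma}

\begin{proof}
Let $\cO$ be a $G$-orbit of edges joining distinct tubes. It forms a regular spanning subgraph of $X$. Let $h_\cO$ and $\eta$ be as in Lemma~\ref{lem:cover}(4). We first find a permutation $\beta$ of $\V(X)$ such that $v\beta(v)\in\cO$ for all $v$, and $\beta$ commutes with $\rho^p$ for some $1\le p\le k$.

If $\eta=0$, take $p=1$ and apply K\H{o}nig's theorem to the regular digraph formed by the arcs of $\cO$ modulo $\rho$. In this case put $\mu=h_\cO$. If $\eta>0$, let $p$ be its numerator. The parity of $\lfloor h_\cO/\eta\rfloor$ is then a $\rho^p$-invariant bipartition of $\cO$. Hence $\cO$ has a $\rho^p$-invariant perfect matching. Let $\beta$ be the corresponding involution, and let $\mu(v)$ be the mean of $h_\cO(v)$ and $h_\cO(\beta(v))$. In both cases
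\begin{equation}
\label{eq:mu}
\mu(\beta(v))=\mu(v)\quad\hbox{and}\quad 0<1-\eta\le\mu(\sigma(v))-\mu(v)<2 .
\end{equation}

Call the edges $v\beta(v)$ {\em chords}, and the orbits of $\alpha=\beta^{-1}\sigma$ {\em lines}. By (\ref{eq:mu}), $\mu$ strictly increases along a line, so the ends of a chord lie on different lines. Every line contains a vertex with $0\le\mu<2$, so there are at most $3w$ lines. They are permuted by $\rho^p$. Any two lines are therefore both preserved by a small positive power of $\rho^p$.

Let $x=uu'$ be a chord. The chords joining the lines of $u$ and $u'$ recur periodically in both directions, with a small period. Let $x^+=vv'$ be the next one in the order given by $\mu$. Let $Y$ be the set of vertices $y$ on the two lines with $\mu(u)<\mu(y)<\mu(v)$. Modify $F$ as follows:
\begin{itemize}
\item delete the edges $y\sigma(y)$ for $y\in Y\cup\{u,u'\}$;
\item add the chords $y\beta(y)$ for $y\in Y$;
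\item add the chords $x$ and $\beta(x^+)$.
\end{itemize}

By the choice of $x^+$, no chord has both ends in $Y$, so the added edges are distinct. Direct the remaining edges of $F$ upwards, and for $y\in Y$ direct $y\beta(y)$ away from $y$. Every vertex other than $u,u'$ has exactly one outgoing edge. Since $\sigma(y)=\beta(\alpha(y))$, every vertex other than $\beta(v),\beta(v')$ has exactly one incoming edge. Thus we have a $2$-factor.

No two directed chords are consecutive, so by (\ref{eq:mu}) there is no directed cycle. The directed paths ending at $u$ and $u'$ are unchanged lower tails, and those starting at $\beta(v)$ and $\beta(v')$ are unchanged upper tails. All other maximal directed paths run from a lower tail to an upper tail. We have obtained a lens in an interval of small length. Its cap is given by $x$ and its cup by $\beta(x^+)$.

Next, we spread these lenses evenly. Let $\mathcal E$ be the set of pairs of tubes joined by an edge of $\cO$. The map $x\mapsto\beta(x^+)$ permutes the chords. Work modulo a power of $\rho^p$ that fixes every tube, and draw an arc from the pair of tubes of $x$ to that of $\beta(x^+)$. This gives a finite directed multigraph on $\mathcal E$ in which every vertex has equal in- and out-valency.

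The image of a lens under $g\in G$ becomes a lens again once the matchings in the gaps not contained in its interval are replaced by those of $F$. The pairs of tubes of the cap and the cup are moved by $g$, and exchange roles if $g\notin G^+$. Add up the images of our multigraph under the finite group induced by $G$ on the tubes and the two directions, reversing the arcs when $g\notin G^+$. Since $G$ is transitive on $\mathcal E$, the sum is regular, and so contains a permutation of $\mathcal E$.

Choosing one $\cO$ for each $G$-orbit of pairs of adjacent tubes, we get a permutation of all these pairs, each step of which is realised by a lens of small length. Such a lens can be translated by a small power of $\rho$ fixing the at most four tubes involved. Hence it occurs in every interval of a suitable small length.

Finally, lift this permutation arbitrarily to a permutation $\Lambda$ of $\E(\Sigma)$. By Lemma~\ref{lem:route} and K\H{o}nig's theorem, we may change the matchings just below a lens so that prescribed strands of the two tubes are led into its cap. Similarly, its cup can be led to prescribed strands.
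\end{proof}

\subsection{Composing lenses}

For adjacent edges $f=uv$ and $e=vx$ of $\Sigma$, let $\theta_{f,e}\colon S\setminus f\to S\setminus e$ map $x$ to $u$ and fix everything else. Suppose that a lens with cup $f$ is followed, higher up, by a lens with cap $e$. A path arriving along $x$ turns back along $v$, and then continues upwards along $u$. No finite cycle is formed. The two lenses therefore form a single lens, whose bijection is the composite of theirs with $\theta_{f,e}$ in between.

Since $\theta_{e,f}=\theta_{f,e}^{-1}$, these maps are voltages on the line graph of $\Sigma$. They define a sliding puzzle similar to those of Wilson \cite{Wilson}: the ends of the current edge are vacant, and every other vertex holds a token.

\begin{lemma}
\label{lem:domino}
Suppose that $\Sigma$ is $2$-connected and has valency at least $3$. Then each set $S\setminus f$ has a partition into at most two classes, such that these partitions correspond under the maps $\theta$. Every even permutation of $S\setminus f$ preserving each class is the voltage of a closed walk of small even length in the line graph.
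\end{lemma}

\begin{proof}
If $u,x,y$ are distinct neighbours of $v$, then the triangle $vu,vx,vy,vu$ has voltage $(x\,y)$. Call a transposition {\em basic} if it arises from a walk that goes to such a triangle, around it, and back the same way. Only the current edge and the positions of two tokens matter, so the length of this walk can be taken to be small. It is always odd.

Let the classes be the orbits of the group generated by the basic transpositions. They correspond under the maps $\theta$. An even permutation preserving each class is a product of an even number, at most $2w^2$, of basic transpositions. It remains to count the classes.

Let the current edge be $uv$. The tokens adjacent to $u$ lie in one class, and so do the tokens adjacent to $v$. We show that a move to an edge $vx$ does not change this pair of classes. For $v$ this is clear, because $v$ has a third neighbour.

Let $P$ be a shortest path from $u$ to $x$ in $\Sigma-v$. Choose neighbours $u'$ of $u$ and $x'$ of $x$ outside $P\cup\{v\}$. Move from $uv$ to the first edge of $P$, and then along $P$ to its last edge. The first move places a token on $v$, and neither this token nor those on $u'$ and $x'$ move afterwards. At the first edge of $P$, the token on $v$ is in the class of the token on $u'$. At the last edge, it is in the class of the token on $x'$. Hence the class around $x$ after the move to $vx$ is the class around $u$ before it.

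Every token can be made adjacent to the current edge by moving towards it. So there are no other classes.
\end{proof}

\subsection{Proof of Claim~\ref{cl:many}}

Suppose first that $\Sigma$ has valency at most $2$, so that it is a cycle. If a tube has more than one strand, then there are two tubes with two strands each. Each tube then has a gap that is a $4$-cycle. If its two strands lie on different cycles in $\Gamma$, switching the matching in this gap merges them. We obtain a $2$-factor with at most two cycles.

Otherwise the tubes are the strands, and $\gamma$ is a rotation or a reflection of $\Sigma$. Some path $x_1,\ldots,x_r$ in $\Sigma$ meets every orbit of $\gamma$ exactly once. By vertex-transitivity, there are two possibilities. Either every vertex has neighbours on both adjacent strands, or every vertex $v$ has neighbours on exactly one, and one of $\sigma^{\pm1}(v)$ has neighbours on the other. In both cases, having entered $x_i$ from $x_{i-1}$ at $v$, we can run through the whole cycle of $x_i$ in $\Gamma$, stop at one of $\sigma^{\pm1}(v)$, and pass to $x_{i+1}$. This gives a Hamilton path.

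Suppose now that $\Sigma$ has valency at least $3$. Then it is $3$-connected, by the theorem of Mader and Watkins (see \cite[Theorem 1.5]{DM}). For $j\in\ZZ$, apply Lemma~\ref{lem:lens} to the interval of length $b$ starting at $1+j(b+2)$, obtaining $\Lambda_j$. Define a layered voltage graph with $Q_i=\E(\Sigma)$ and $P_e=S\setminus e$ as follows. Join $e\in Q_{2j}$ to $\Lambda_j(e)\in Q_{2j+1}$, with the bijection of the corresponding lens as voltage. Join $f\in Q_{2j+1}$ to every adjacent edge $e\in Q_{2j+2}$, with voltage $\theta_{f,e}$.

Fix $e_0\in Q_0$, put $T=S\setminus e_0$, and start from the identity state. An ascending walk ending in a state $\phi$ over $f$, at an odd level, describes a lens with cap $e_0$, cup $f$ and bijection $\phi$. If the walk has small length, this gives a $2$-factor of $\Gamma$.

Suppose that $\gamma(f)\subseteq T$. There are two bijections $\gamma'\colon S\setminus f\to T$ that agree with $\gamma$ outside $\gamma^{-1}(e_0)$. The cycles of $\gamma'\phi$ avoiding $\gamma(f)$ correspond to cycles of the $2$-factor. The rest of the $2$-factor consists of two paths from the cup to the cap, which form a single cycle. Hence the $2$-factor has at most as many cycles as $\gamma'\phi$. Call a state at an odd level {\em good} if $\gamma(f)\subseteq T$ and $\gamma'\phi$ has at most two cycles for one of the two choices of $\gamma'$.

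We verify the hypothesis of Lemma~\ref{lem:ascend}. From a given vertex, step to an odd level if necessary. Any walk of even length in the line graph can be followed by moving back and forth between this level and the next. The line graph is connected and contains triangles, so we can reach a uniformly chosen edge $f$ in this way, using a fixed walk for each $f$. Then use Lemma~\ref{lem:domino} to apply a uniformly chosen even permutation preserving each class.

Fix a state over the initial vertex. It determines a partition of $T$ into at most two classes, which does not depend on $f$. The graph $\Sigma-\gamma^{-1}(e_0)$ is connected. Hence there is an edge $f$ such that $\gamma(f)$ lies in $T$ and meets every class. Let $\phi$ be the state on arrival at $f$. If there are two classes, then the two permutations $\gamma'\phi$ differ by a transposition between the classes, so one of them does not preserve each class. By Lemma~\ref{lem:count}, the final state is good with probability at least $w^{-4}$.

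Lemma~\ref{lem:ascend} now applies with a small $M$. It gives a $2$-factor of $\Gamma$ with at most two cycles. This completes the proof of Claim~\ref{cl:many}. \qed

\section{Covers with one tube and the proof of Claim~\ref{cl:one}}
\label{sec:one}

Suppose that $X$ has only one tube. In this section we use only tight edges. We may assume that the heights are integers. Let $V_i$ be the layer of height $i$, and identify it with $S$. A perfect matching of a gap is then a permutation of $S$, and $\sigma$ gives the identity. The group $K$ of height-preserving elements of $G$ is transitive on each layer.

A {\em cell} is a component of a gap. It meets the same strands in both layers, so we also regard it as a subset of $S$. Call the gap between $V_i$ and $V_{i+1}$, and its cells, {\em even} or {\em odd} according to the parity of $i$. Cells of the same parity have the same size and valency. By vertex-transitivity, the size of the intersection of the two cells at a vertex does not depend on the vertex. The idea of switching matchings cell by cell goes back to Rankin \cite{Rankin}.

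\subsection{Cells of valency at least three}
\label{ssec:three}

Suppose that every cell of valency $2$, if there are any, is contained in a cell of valency at least $3$ in an adjacent gap. Consider the layered voltage graph with one vertex in each level, position set $S$, and an edge for each perfect matching of the corresponding gap. Put $T=S$, and call $\phi$ good if $\gamma\phi$ has at most two cycles.

Contracting the edges of $F$ in a cell of valency at least $3$ gives a digraph as in Lemma~\ref{lem:digraph}. Each of its cycles is the permutation of a perfect matching of the gap. Hence every $3$-cycle within such a cell, at small distance from a given level, is the voltage of a closed walk of small length at that level. By Lemma~\ref{lem:route}, the supports of these $3$-cycles connect $S$. By Lemma~\ref{lem:three}, every even permutation is the voltage of a closed walk of small length. Lemmas~\ref{lem:count} and~\ref{lem:ascend} now give a $2$-factor of $\Gamma$ with at most two cycles.

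\subsection{Cells of valency two}

In the remaining case we may choose the origin of $h$ so that the even cells have valency $2$, and so that they are at least as large as the odd cells if these also have valency $2$. An even cell is then not properly contained in an adjacent odd cell. It is a cycle with lower vertices $a_i$, upper vertices $b_i$, and edges $a_ib_i$ and $a_ib_{i+1}$, where $i\in\ZZ_\ell$.

The stabiliser of this cell in $K$ is transitive on both sides. It induces all $\ell$ rotations that preserve the sides. Indeed, otherwise it would induce a group that is regular on both sides and contains a reflection, whereas a reflection preserving the sides fixes a vertex.

Suppose that $\ell=w$. If $L$ is even, then the even gaps partition $\V(\Gamma)$ into cycles. Enter each of them at a lower vertex, run through it to an adjacent upper vertex, and ascend to the next. This is a Hamilton path.

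If $\ell=w$ and $L$ is odd, then every gap is a single cycle. As $w\ge3$, the group $K$ acts faithfully on each layer. It thus has a unique cyclic subgroup $R$ of order $w$, which rotates every gap. The normal subgroups $K$ and $\langle z\rangle$ meet trivially, so they commute. Hence $\gamma$ centralises the regular group $R$, and so belongs to it. Switching the matching in a gap multiplies $\gamma$ by a generator of $R$. The subproducts of any $w$ generators exhaust $R$, because each further generator enlarges a proper non-empty subset. So we can make $\gamma$ a $w$-cycle, and $\Gamma$ has a Hamilton cycle.

From now on, let $\ell<w$. We partition each layer into {\em parts}. If the odd cells are not contained in adjacent even cells, the parts are the odd cells at that layer. Otherwise they are the cells of the even gap on the far side of the adjacent odd gap. These partitions are $K$-invariant.

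The non-empty intersections of a part with an even cell at the same layer all have the same size. This size is less than $\ell$ and less than the size of a part. For the first kind of part this is clear. For the second kind, equality would mean that all even gaps have the same cells, and the tube would be disconnected. By invariance under rotations, there is a proper subgroup $J$ of $\ZZ_\ell$ such that the parts meet each side of each even cell in the cosets of $J$.

\subsection{Moving an end of the path}

Define a layered voltage graph with $Q_i=V_i$ and $P_u=V_i\setminus\{u\}$. We call the current vertex $u$ the {\em hole}. For each $u\in V_i$ and each perfect matching $N$ of the gap above $V_i$ there is one edge, defined as follows.
\begin{itemize}
\item If the gap is odd, the hole goes to $N(u)$ and the voltage is the restriction of $N$. The corresponding edges of $X$ are those of $N$ other than $uN(u)$.
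\item If the gap is even, the hole goes to the upper neighbour $u'$ of $u$ other than $N(u)$. The voltage maps $N^{-1}(u')$ to $N(u)$ and agrees with $N$ elsewhere. The corresponding edges of $X$ are those of $N$ together with $uu'$. They contain the path $N^{-1}(u'),u',u,N(u)$.
\end{itemize}
For fixed $N$ the holes are mapped bijectively, so the multigraphs are regular. The construction is invariant under $\rho$. The hole can cross any tight edge, in either direction, with arbitrary matchings in the other cells of the gap.

\begin{lemma}
\label{lem:hole}
Every even permutation of $P_u$ is the voltage of a closed walk of small length at $u$.
\end{lemma}

\begin{proof}
Consider the $3$-cycles that arise by following some walk, then a closed walk of length at most $20w$, and then the first walk in reverse. Only the hole and three tokens matter, modulo $\rho$, so the first walk can be taken to have length at most $2w^4$. Let the {\em classes} be the components of the hypergraph of supports of these $3$-cycles. Voltages map classes to classes. By Lemma~\ref{lem:three}, it suffices to show that there is only one class.

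{\em Step 1: if the hole is on an even cell at $a_0$, then the part containing $a_1$ lies in one class.}
Let $U$ be any part not containing the hole. Walk to the gap in which $U$ is a cell, cross it, and return with a matching that differs only in $U$. These closed walks have length at most $4$. Their voltages generate a group that is transitive on $U$ and fixes all other positions.

Now let $U$ be the part containing $a_1$, and let $U'$ be the part containing $b_0$. Move the hole from $a_0$ to $b_1$. Since $1\notin J$, we have $a_0\notin U$ and $b_1\notin U'$. The voltage maps $a_1$ to $b_0$, and $a_i$ to $b_i$ for $i\ne0,1$. Thus $a_1$ is the only position of $U$ in this cell that is mapped into $U'$. In any other cell of the gap, $U$ and $U'$ each occupy at most one coset of $J$. One of the two matchings of that cell therefore maps no position of $U$ into $U'$, and we choose it.

Pulling $U'$ back along this edge, we obtain two transitive groups whose supports meet only in $a_1$. The commutator of two elements moving $a_1$, one from each group, is a $3$-cycle. Each element can be chosen as a product of at most $w$ generators, and so that the $3$-cycle moves $a_1$ and any prescribed position of $U$. This proves Step~1. The same argument applies to $a_{-1}$, and when the hole is in the upper layer.

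{\em Step 2: the tokens on the even cell containing the hole, and those in all parts meeting this cell, lie in one class.}
Move the hole around the cell along $a_0,b_1,a_1,b_2,\ldots$, using $\sigma$ in the other cells. The tokens outside the cell stay on their strands. The tokens on the cell keep their cyclic order, and at each step the token just ahead of the hole becomes the token just behind it.

Let $t_i$ be the token initially at $a_i$, for $1\le i\le\ell-1$, and read the subscripts of the tokens modulo $\ell-1$. After $2\ell r$ steps the hole is at $a_0$, and $a_1$ holds $t_{1+2r}$. After $2\ell r+4$ steps the hole is at $a_2$, and $a_1$ holds $t_{4+2r}$. At all these times $U$ lies in one class, by Step~1. Since $U$ has a position outside the cell, all the tokens $t_i$ lie in the class of the token on that position. The same argument applies to every part meeting the cell, in either layer. This proves Step~2.

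{\em Step 3: there is only one class.}
Call the class in Step~2 the {\em main class}. It does not change when the hole crosses an even gap, since the tokens on the cell remain on it. It does not change when the hole crosses an odd gap, since the tokens in the part of the hole move to the new part or the new even cell of the hole.

Given any token, lead the hole through the tube towards the strand of that token, using $\sigma$ in every cell that the hole is not crossing. The token stays on its strand until it lies in the cell being crossed. This happens no later than the step at which the hole would reach that strand. At that moment the token is in the even cell or in the part of the hole, and so belongs to the main class.
\end{proof}

\subsection{Proof of Claim~\ref{cl:one}}

It remains to treat the case $\ell<w$. Fix $u_0\in V_0$, put $T=S\setminus\{u_0\}$, and start from the identity state. Extend a state $\phi$ over $u$ to a permutation of $S$ by $\phi(u_0)=u$. Call it {\em good} if its level is even and $\gamma\phi$ is a $w$-cycle.

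Suppose that an ascending walk of small length ends in a good state over $u$. Take the corresponding edges of $X$, continue along $F$ from the layer of $u$ onwards, and omit the closing edge into $u_0$. The paths traced by the tokens pass through all earlier holes. Starting at $u$, we traverse these paths in the order given by $\gamma\phi$. Hence we obtain a Hamilton path of $\Gamma$.

We verify the hypothesis of Lemma~\ref{lem:ascend}. After at most one step, we are at an even level. We first arrange that $\gamma(u)\ne u_0$ and that $\gamma\phi$ has the sign of a $w$-cycle.

If $\ell\ge3$, ascending two levels with $N=\sigma$ changes the sign. Four steps around the even cell then move the hole without changing the sign. If $\ell=2$, two steps around the even cell move the hole. Crossing the gap and returning with the matching switched in another cell then changes the sign without moving the hole. In either case, one of four walks achieves both conditions, and the four walks do not depend on the state.

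Choose one of these walks at random, and then use Lemma~\ref{lem:hole} to apply a uniformly chosen even permutation of $P_u$. Exactly $(w-2)!$ of the $w$-cycles map $u_0$ to a prescribed other point. The final state is therefore good with probability at least $1/(4w)$. Lemma~\ref{lem:ascend} applies with a small $M$, and Claim~\ref{cl:one} follows. \qed

\section{Graphs of large diameter and the proof of Theorem~\ref{the:main}}
\label{sec:proof}

{\bf Proof of Theorem~\ref{the:main}.}
Let $C\ge5$ be a constant for which Claims~\ref{cl:many} and~\ref{cl:one} hold, and put $c=1/(4C)$. Let $\Gamma$ have diameter $D\ge n^{1-c}$, and put $\kappa=n^c$. A connected vertex-transitive graph on at least three vertices is $2$-connected, so $D\le n/2$. Hence $\kappa\ge2$ and $D\ge\kappa^{19}$.

There are at least $D/5$ integers $r$ with $D/4\le r<D/2$. The balls of these radii about a fixed vertex have disjoint boundaries. One of them, say $A$, therefore satisfies
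\[
k:=|\partial A|\le5n/D\le\kappa^4 .
\]
Two balls of radius less than $D/2$ about vertices at distance $D$ are disjoint, so $|A|\le n/2$. Moreover $|A|\ge D/4>2k^3+k^2$ and $D\ge31(k+1)^2$. By Theorem~\ref{the:DM}, $\Gamma$ is $(s,t)$-ring-like with $2st\le k$. Since $k^C\le\kappa^{4C}=n$, one of the two claims gives a Hamilton path. \qed
\medskip

{\bf Proof of Corollary~\ref{cor:main}.}
In each case we show that the diameter $D$ is at least $n^{1-c}$.

(1) Deleting some set of at most $n^{c/2}+1$ vertices leaves components of order at most $n/2$. A union $A$ of these components satisfies $n/4\le|A|\le n/2$. The inequality $|\partial A|\ge|A|/(D+1)$ of Babai and Szegedy \cite{BS} (see \cite[Theorem 1.11]{DM}) gives the bound.

(2) Let $d$ be the greatest common divisor of the fibre sizes. By \cite[Lemma 3.3]{PT}, the index of a vertex changes by at most $u$ modulo $d$ along an edge. Hence $D\ge\lfloor d/2\rfloor/u\ge d/(3u)$.

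(3) Let $g$ be the automorphism, let $q$ be the number of its orbits, and let $H$ be its centraliser. Then $g$ is semiregular of order $n/q$. Choose representatives $v_1,\ldots,v_q$ of the orbits. For $x\in H$ write $x(v_i)=g^{e_i}(v_{i'})$, and put $\psi(x)=g^{e_1+\cdots+e_q}$. Then $\psi$ is a homomorphism with $\psi(g)=g^q$, so $|\psi(H)|\ge n/q^2$.

An automorphism of $\Gamma$ fixing a vertex $v$ has order at most $6$ by \cite[Theorem 1.5]{PTV}. Hence the cyclic group $Z=\psi(H)/\psi(H_v)$ has order at least $n/(6q^2)$. The map $x(v)\mapsto\psi(x)\psi(H_v)$ sends $\V(\Gamma)$ onto $Z$. Along an edge, its value changes by an element of a fixed inverse-closed set of size at most $3$. It follows that $|Z|\le4D+2$, which gives the bound. \qed

\begin{thebibliography}{99}

\bibitem{Alspach} B.~Alspach, Lifting Hamilton cycles of quotient graphs, {\em Discrete Math.} {\bf 78} (1989), 25--36.

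\bibitem{Babai} L.~Babai, On the diameter of Eulerian orientations of graphs, {\em Proc.\ 17th ACM--SIAM Symposium on Discrete Algorithms} (2006), 822--831.

\bibitem{BS} L.~Babai and M.~Szegedy, Local expansion of symmetrical graphs, {\em Combin.\ Probab.\ Comput.} {\bf 1} (1992), 1--11.

\bibitem{BDMP} B.~Bedert, N.~Dragani\'c, A.~M\"uyesser and M.~Pavez-Sign\'e, The Lov\'asz conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.

\bibitem{CHM} D.~Christofides, J.~Hladk\'y and A.~M\'ath\'e, Hamilton cycles in dense vertex-transitive graphs, {\em J.\ Combin.\ Theory Ser.\ B} {\bf 109} (2014), 34--72.

\bibitem{DM} M.~DeVos and B.~Mohar, Small separations in vertex transitive graphs, arXiv:1110.4885.

\bibitem{Jones} G.~A.~Jones, Primitive permutation groups containing a cycle, {\em Bull.\ Aust.\ Math.\ Soc.} {\bf 89} (2014), 159--165.

\bibitem{KM} K.~Kutnar and D.~Maru\v{s}i\v{c}, Hamilton cycles and paths in vertex-transitive graphs: current directions, {\em Discrete Math.} {\bf 309} (2009), 5491--5500.

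\bibitem{LMM} F.~Lehner, F.~Maghsoudi and B.~Miraftab, Hamiltonicity of transitive graphs whose automorphism group has $\ZZ_p$ as commutator subgroups, arXiv:2412.08105.

\bibitem{MZ} J.~Ma and Z.~Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.

\bibitem{MR} B.~Miraftab and T.~R\"uhmann, Hamilton circles in Cayley graphs, arXiv:1609.01119.

\bibitem{PT} P.~Poto\v{c}nik and M.~Toledo, Finite cubic graphs admitting a cyclic group of automorphisms with at most three orbits on vertices, arXiv:2003.05186.

\bibitem{PTV} P.~Poto\v{c}nik, M.~Toledo and G.~Verret, On orders of automorphisms of vertex-transitive graphs, arXiv:2106.06750.

\bibitem{Rankin} R.~A.~Rankin, A campanological problem in group theory, {\em Proc.\ Cambridge Philos.\ Soc.} {\bf 44} (1948), 17--25.

\bibitem{Wilson} R.~M.~Wilson, Graph puzzles, homotopy, and the alternating group, {\em J.\ Combin.\ Theory Ser.\ B} {\bf 16} (1974), 86--96.

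\end{thebibliography}

\end{document}
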